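\documentclass[11pt]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\eg}{\mathsf{eg}}
\renewcommand{\phi}{\varphi}

\title{Approximating the Euler genus of general graphs\\ by cutting a spanning forest}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kawarabayashi and Sidiropoulos proved that an $n$-vertex graph of Euler genus $g$
can be embedded in polynomial time into a surface of Euler genus
$O(g^{256}\log^{189}n)$. We give a short, self-contained proof of this theorem,
with the stronger bound $O(g\log^2 n)$. The algorithm cuts a spanning forest until
its trees pass certain planarity tests, draws the vertices of each tree on a
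separate sphere, and joins the spheres by tubes. Two classical results on spanning
trees of small degree improve the bound further, to $O(g\log n)$.
\end{abstract}

\section{Introduction}

A \emph{drawing}, or \emph{embedding}, of a graph into a surface represents the
vertices by distinct points and the edges by arcs that meet only at common ends.
The \emph{Euler genus} of a closed connected surface $\mathcal S$ is
$2-\chi(\mathcal S)$. For a graph $G$, we write $\eg(G)$ for the least Euler genus
of a surface, orientable or not, into which $G$ can be drawn.

Whether $\eg(G)=0$ can be decided in linear time \cite{HT}, and so can
embeddability into any fixed surface \cite{Mohar99,KMR}. When the surface is part of
the input, the problem is NP-hard \cite{Thomassen}. This leads to the question of how
close to $\eg(G)$ a polynomial-time algorithm can get. The first non-trivial answer
for general graphs is due to Kawarabayashi and Sidiropoulos \cite{KS15}. The purpose
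of this paper is to give a simpler proof of their theorem.

\paragraph{Our results.}
The proof yields a polylogarithmic approximation ratio.

\begin{theorem}[Approximating the Euler genus]\label{thm:main}
A deterministic polynomial-time algorithm embeds any given $n$-vertex graph $G$ into
a surface of Euler genus at most $c\cdot\eg(G)\lceil\log_2 n\rceil^2$, where
$c=5\cdot 10^4$.
\end{theorem}

Given also an integer $g$, we can compare the Euler genus of the output with
$cg\lceil\log_2 n\rceil^2$. If it is larger, then $\eg(G)>g$. This gives the main
theorem of \cite{KS15}, where the bound is $O(g^{256}\log^{189}n)$.

\begin{corollary}\label{cor:KS}
Given $G$ and $g$, one can in polynomial time either correctly report that
$\eg(G)>g$, or embed $G$ into a surface of Euler genus $O(g\log^2 n)$.
\end{corollary}

As in \cite{KS15}, the dependence on $n$ can be removed by running the exact
$2^{O(g)}n$-time algorithm of \cite{KMR} when $g\le\log_2 n$. The resulting bound is
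$O(g^3)$.

The proof of Theorem~\ref{thm:main} uses only planarity testing and textbook facts
about graphs and surfaces. Replacing one greedy step by known results saves a
logarithm.

\begin{theorem}\label{thm:log}
The Euler genus of general graphs has a polynomial-time $O(\log n)$-approximation
algorithm, which also outputs an embedding.
\end{theorem}

Our surfaces may be non-orientable, and we claim nothing about the orientable genus.

\paragraph{Previous work on approximating the genus of graphs.}
For bounded degree, Chen, Kanchi and Kanevsky \cite{CKK} gave an
$O(\sqrt n)$-approximation. Chekuri and Sidiropoulos \cite{CS} obtained embeddings of
Euler genus $O(g^{12}\log^{19/2}n)$, and Kawarabayashi and Sidiropoulos \cite{KS19}
later reached a polylogarithmic ratio. For unbounded degree there are algorithms for
certain apex graphs \cite{Mohar01}, for graphs with a given Hamiltonian path
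\cite{MNS}, and for dense graphs \cite{JM}.

The only earlier proof for general graphs that we know of is the one in \cite{KS15}.
It follows \cite{CS} in reducing the treewidth by means of flat grid minors, which
leaves a graph that is planar apart from a few apices. It then handles the apices by
a long series of decompositions, ending with face covers and SPQR trees. Our proof
needs none of these steps.

\subsection{Overview of the algorithm}

We partition the vertices into connected parts and draw each part on its own sphere,
with every neighboring part shrunk to a point. Suppose that any two adjacent parts
agree on the cyclic order of the edges between them. Then one tube carries all these
edges, and $k$ parts give Euler genus $O(k+g)$. An agreed order for two parts can be
read from a single planar drawing that contains both. Moreover, since a part is
connected, the orders chosen for its different neighbors never conflict. So it
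suffices to find a partition in which adjacent parts pass a planarity test.

The parts are the trees of a spanning forest. While some tests fail, we take a
maximal family of disjoint failing pairs and cut their trees at centroids. The test
is chosen so that cutting only shrinks the graphs being tested, and therefore
$O(\log n)$ rounds suffice. A counting lemma shows that each round cuts only $O(g)$
trees. Finally, a cut creates few new trees if the forest has small degree, and the
same counting lemma lets us start from such a forest.

\paragraph{Tools from earlier work.}
Spheres joined by tubes, with matching cyclic orders at the two ends of each tube,
are the setting of atomic embeddability \cite{FT} and synchronized planarity
\cite{BFR}. Lemma~\ref{lem:hubs} rests on the classical description of the possible
rotations at a vertex that underlies PQ-trees \cite{BL}. Counting parallel
non-contractible cycles is a standard way to bound the genus from below; see
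\cite[Chapter~4]{MT} and \cite{Mohar01,KS15,HK}. Removing planar pieces behind small
separators is also standard, and a normalization of this kind appears in \cite{CS}.
Growing a forest of small degree by repeated matchings is in the spirit of
\cite{FR90}. The closest precedent for working along a spanning tree is \cite{MNS},
where the tree is a Hamiltonian path. We prove the forms of these ideas that we need.

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:algo} states three lemmas
and deduces Theorem~\ref{thm:main}. Section~\ref{sec:count} proves the counting
lemma. The three lemmas are proved in Sections~\ref{sec:forest}, \ref{sec:cut}
and~\ref{sec:embed}, and Theorem~\ref{thm:log} in Section~\ref{sec:log}.

\section{Preliminaries}\label{sec:prelim}

Graphs are simple unless called multigraphs, and they need not be connected. From now
on, $G$ has at most $n$ vertices, $\ell=\lceil\log_2 n\rceil$, and $g\ge1$ is an
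integer with $\eg(G)\le g$. The value of $g$ is used only in the analysis. Taking
minors does not increase the Euler genus.

We identify a connected component with its vertex set, and write $E(A,B)$ for the set
of edges between disjoint vertex sets $A$ and $B$. For a forest $F\subseteq G$ and a
set $U\subseteq V(G)$, let
\[
F+U
\]
denote the subgraph of $G$ consisting of $F$, the vertices of $U$, and all edges of
$G$ with at least one end in $U$.

Planar drawings are drawings into the sphere. The \emph{rotation} at a vertex is the
cyclic order of the edges around it. \emph{We always identify a cyclic order with its
reverse.} Algorithms store a drawing in the usual way, as a rotation system with edge
signatures \cite{MT}. Passing to this representation does not increase the Euler
genus, and each cut-and-paste operation that we perform on it takes polynomial time.

We use two standard facts about a surface $\mathcal S$ of Euler genus at most $g$.

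\begin{fact}[Euler's formula]\label{fact:euler}
If a multigraph with $v\ge1$ vertices and $e$ edges is drawn into $\mathcal S$, and
$f$ of its faces are open disks, then $v-e+f\ge 2-g$. A simple graph drawn into
$\mathcal S$ has $e\le 3v+3g$, and $e\le 2v+2g$ if it is bipartite.
\end{fact}

\begin{fact}[Intersection numbers]\label{fact:form}
The space $H_1(\mathcal S;\mathbb Z_2)$ has dimension at most $g$. The intersection
number modulo $2$, written $\alpha\cdot\beta$, is a symmetric bilinear form on it. We
have $\alpha\cdot\beta=0$ if the closed curves $\alpha,\beta$ are disjoint or one of
them is contractible. If a connected graph is drawn into $\mathcal S$ and the form
vanishes on its cycle space, then a regular neighborhood of the graph is a sphere
with holes, and so the graph is planar.
\end{fact}

\section{The algorithm}\label{sec:algo}

\begin{definition}[Parts and bad pairs]
Let $F$ be a spanning forest of $G$. The vertex sets of its trees are its
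\emph{parts}. A part is \emph{large} if it has at least two vertices. Two parts are
\emph{adjacent} if an edge of $G$ joins them. Two large parts $A,B$ that are adjacent
or equal form a \emph{bad pair} if $F+(A\cup B)$ is non-planar.
\end{definition}

The following three lemmas correspond to the three steps of the algorithm.

\begin{lemma}[Computing a forest of small degree]\label{lem:forest}
In polynomial time one can compute a minor $G'$ of $G$, and a spanning forest of $G'$
with at most $39g$ parts and maximum degree at most $6\ell$. Any drawing of $G'$ can
be turned in polynomial time into a drawing of $G$ into the same surface.
\end{lemma}

\begin{lemma}[Eliminating bad pairs]\label{lem:cut}
Given a spanning forest of $G$ with $k$ parts and maximum degree at most $\Delta$,
one can compute in polynomial time a spanning forest with no bad pair and at most
$k+1184\,g\Delta\ell$ parts.
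\end{lemma}

\begin{lemma}[Embedding graphs with no bad pairs]\label{lem:embed}
Given a spanning forest of $G$ with $k$ parts and no bad pair, one can compute in
polynomial time a drawing of $G$ into a surface of Euler genus at most $6k+6g$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $G$ is planar, output a planar drawing. Otherwise, analyze the following steps
with $g=\eg(G)$.

\textbf{Step 1: Computing a forest.}
Obtain $G'$ and a spanning forest from Lemma~\ref{lem:forest}. As $G'$ is a minor of
$G$, we have $\eg(G')\le g$.

\textbf{Step 2: Cutting the forest.}
Apply Lemma~\ref{lem:cut} to $G'$. This gives a spanning forest with no bad pair and
with $k\le 39g+7104\,g\ell^2$ parts.

\textbf{Step 3: Embedding.}
Draw $G'$ by Lemma~\ref{lem:embed}, and convert the result into a drawing of $G$ by
Lemma~\ref{lem:forest}. The Euler genus is at most $6k+6g\le 5\cdot10^4 g\ell^2$.
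\end{proof}

\section{Counting non-planar components}\label{sec:count}

Apart from Euler's formula, the next lemma is our only use of the bound
$\eg(G)\le g$.

\begin{lemma}[Counting lemma]\label{lem:count}
Let $F\subseteq G$ be a forest. There are at most $37g$ components $U$ of $G-V(F)$
for which $F+U$ is non-planar.
\end{lemma}

\begin{proof}
Fix a drawing of $G$ into a surface of Euler genus at most $g$. Suppose that
$U_1,\dots,U_m$ are such components, with $m>37g$. Let $H_i$ be the component of
$F+U_i$ that contains $U_i$. The other components of $F+U_i$ are trees, so $H_i$ is
non-planar.

\medskip
\textbf{Step 1: Finding non-contractible cycles through few trees.}
Form a spanning tree of $H_i$ from a spanning tree of $G[U_i]$, the trees of $F$ that
lie in $H_i$, and one edge from $U_i$ to each of these trees. Each fundamental cycle
meets at most one tree of $F$, meets it in a path, and has its remaining vertices in
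$U_i$. The fundamental cycles span the cycle space. Hence, by Fact~\ref{fact:form},
two of them, $\alpha_i$ and $\beta_i$, possibly equal, satisfy
$\alpha_i\cdot\beta_i=1$. Neither is contractible.

Choose a maximal set $M$ of indices such that no tree of $F$ meets
$\alpha_i\cup\beta_i$ for two different $i\in M$. These unions are pairwise disjoint,
so $\alpha_i\cdot\beta_j=0$ for distinct $i,j\in M$. The classes of the $\alpha_i$,
$i\in M$, are therefore linearly independent, and $|M|\le g$. Mark the trees that
meet $\alpha_i\cup\beta_i$ for some $i\in M$; there are at most $2g$ of them. By
maximality, for each of the more than $36g$ indices $i\notin M$, some cycle
$\gamma_i\in\{\alpha_i,\beta_i\}$ meets a marked tree.

\medskip
\textbf{Step 2: Finding five parallel cycles.}
Surround each marked tree by a thin closed disk, and shrink each disk to a point. The
cycles $\gamma_i$ become non-contractible loops that are disjoint except at their
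base points. Consider the drawn multigraph formed by these loops and their at most
$2g$ base points. Call a face a \emph{digon} if it is a disk whose boundary walk
consists of two distinct loops, each traversed once. While there is a digon, delete
one of its two loops.

Let $e$ loops remain. No disk face has a boundary walk of length one, since the loops
are non-contractible. If a disk face has a boundary walk of length two, then this
walk traverses one loop twice, the closure of the face is the whole surface, and
$e=1$. Otherwise there are at most $2e/3$ disk faces, and Fact~\ref{fact:euler} gives
$e\le 3(2g+g-2)$. In both cases $e\le 9g$.

Put the deleted loops back in reverse order. Each returns alongside a loop that is
already present. Thus all the loops are arranged in at most $9g$ sequences, in which
consecutive loops bound a digon. Some sequence has at least five loops. Renumber so
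that $\gamma_1,\dots,\gamma_5$ are consecutive in it.

\medskip
\textbf{Step 3: Showing that $H_2$ or $H_4$ is planar.}
Undo the shrinking. Let $T$ be the tree that meets $\gamma_1,\dots,\gamma_5$, and let
$D$ be its disk. The two digons between $\gamma_1$ and $\gamma_3$ form a rectangle
$R$. Two opposite sides of $R$ run along $\gamma_1$ and $\gamma_3$, and the other two
are disjoint arcs $I,J$ of $\partial D$. In the same way, the digons between
$\gamma_3$ and $\gamma_5$ form a rectangle $R'$, attached to $D$ along arcs $I',J'$.

The set $H_2\setminus D$ is connected, because $U_2$ is connected and every tree of
$F$ in $H_2$ is joined to $U_2$. It avoids $\gamma_1$ and $\gamma_3$, which outside
$D$ use only vertices of $U_1\cup U_3$ and edges incident to them. It also contains
$\gamma_2\setminus D$. Hence $H_2\subseteq D\cup R$, and $H_2$ meets $\partial D$
only in the interiors of $I$ and $J$. The same holds for $H_4$ with $R',I',J'$.

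Since $H_2$ is non-planar, $D\cup R$ is not an annulus, so it is a M\"obius band.
Thus the strip $R\cup R'$ is attached to $D$ with a twist. Consequently $D\cup R'$ is
also a M\"obius band, and the four arcs occur around $\partial D$ in the order
$I,I',J,J'$.

As $D$ is a thin neighborhood of $T$, the set $D\setminus T$ is a union of disjoint
\emph{spokes}, one leading from each $p\in\partial D$ to a point $\rho(p)\in T$. Here
$\rho$ is continuous, and the initial segments of the edges leaving $T$ are among the
spokes. Let $X$ and $Y$ be the two closed arcs of $\partial D$ between $I$ and $J$.

Suppose that $\rho(p)=\rho(q)$ for some $p\in X$ and $q\in Y$. The spokes at $p$ and
$q$ form an arc across $D$ that separates $I$ from $J$ and meets $H_2$ only at
$\rho(p)$. Cutting $D\cup R$ along this arc gives a disk. This disk contains $H_2$,
with one point split into two copies on the boundary. Place the disk in the sphere
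and reunite the two copies outside it. This is a planar drawing of $H_2$, a
contradiction.

So $\rho(X)$ and $\rho(Y)$ are disjoint closed connected subsets of the tree $T$.
Each of the connected sets $\rho(I)$ and $\rho(J)$ meets both of them, and hence
contains the shortest arc of $T$ that joins them. Thus $\rho(p)=\rho(q)$ for some
$p\in I$ and $q\in J$. These points lie one in each of the two closed arcs between
$I'$ and $J'$. The argument of the previous paragraph now shows that $H_4$ is planar,
again a contradiction.
\end{proof}

\section{Computing a forest of small degree}\label{sec:forest}

A graph such as $K_{2,n}$ has no spanning forest with both few parts and small
degree. We first remove pieces of this kind, and then build the forest greedily.

Let $C$ be a non-empty connected vertex set with at most two neighbors outside $C$.
Let $C^+$ consist of $C$, all edges with an end in $C$, and, if there are two
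neighbors, an edge joining them. We call $C$ \emph{removable} if $C^+$ is planar.

\begin{lemma}\label{lem:tough}
If $G$ has no removable set, then for every $S\subseteq V(G)$ the graph $G-S$ has at
most $3|S|+39g$ components.
\end{lemma}

\begin{proof}
Suppose that $t$ components have at least three neighbors. Contracting them yields a
simple bipartite minor with $t+|S|$ vertices and at least $3t$ edges. By
Fact~\ref{fact:euler}, $t\le 2|S|+2g$.

Start with the edgeless forest $F$ on $S$, and go through the components with exactly
two neighbors. Whenever the two neighbors lie in different trees of $F$, add to $F$ a
path that joins them through the component. This uses at most $|S|$ components.

Every unused component $C$ with at most two neighbors is a component of $G-V(F)$, and
its neighbors lie in one tree of $F$. So $F+C$ contains a subdivision of the
non-planar graph $C^+$. By Lemma~\ref{lem:count} there are at most $37g$ such
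components. Adding the three bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:forest}]
While there is a removable set $C$, delete it and, if it has two non-adjacent
neighbors, join them by an edge. Removable sets can be found by trying all components
left by the deletion of at most two vertices. Each step produces a minor. It can be
undone in any drawing without changing the surface. Indeed, if $C$ has two neighbors
$x,y$, then $C^+-xy$ can be drawn in a disk with $x,y$ on the boundary, and we insert
this disk alongside the edge $xy$. If $C$ has fewer neighbors, we insert $C^+$ in a
face, at its neighbor if it has one. Let $G'$ be the final graph.

Start with the edgeless spanning forest of $G'$, and perform $6\ell$ rounds. In each
round, scan the edges of $G'$. Add an edge to the forest if its ends lie in different
parts and neither end has received an edge in this round. Each round adds a matching,
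so the final maximum degree is at most $6\ell$.

Consider a round that starts with $k$ parts and adds $\mu$ edges, and let $S$ be the
set of their $2\mu$ ends. After the round, no edge of $G'-S$ joins different parts,
since such an edge would have been added. Of the $k-\mu$ parts, at most $\mu$ are
contained in $S$, because each such part contains a new edge. Every other part
contains a component of $G'-S$. Lemma~\ref{lem:tough} gives
\[
k-2\mu\le 6\mu+39g,\qquad\text{and hence}\qquad (k-\mu)-39g\le\tfrac78\,(k-39g).
\]
As $n(7/8)^{6\ell}<1$, the final forest has at most $39g$ parts.
\end{proof}

\subsection{Saving a logarithmic factor}\label{sec:log}

This subsection is not needed for Theorem~\ref{thm:main}. It uses two known results.
Win \cite{Win} proved that, for $d\ge3$, a connected graph has a spanning tree of
maximum degree at most $d$ if deleting any vertex set $S$ leaves at most $(d-2)|S|+2$
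components. F\"urer and Raghavachari \cite{FR94} find, in polynomial time, a spanning
tree whose maximum degree exceeds the least possible by at most one.

\begin{proof}[Proof of Theorem~\ref{thm:log}]
Let $g=\eg(G)\ge1$, and let $G'$ be as above. Form $G'_b$ from $G'$ by adding $b$ new
vertices, each adjacent to all other vertices. Deleting a set $S$ from $G'_{13g}$
leaves a connected graph unless $S$ contains all the new vertices. In that case it
leaves at most $3(|S|-13g)+39g=3|S|$ components, by Lemma~\ref{lem:tough}. So
$G'_{13g}$ has a spanning tree of maximum degree at most $5$.

Run the algorithm of \cite{FR94} on $G'_1,G'_2,\dots$ until it returns a tree of
maximum degree at most $6$. This happens for some $b\le13g=O(n^2)$. Deleting the new
vertices leaves a spanning forest of $G'$ with maximum degree at most $6$ and at most
$6b\le78g$ parts. Using this forest in the proof of Theorem~\ref{thm:main} gives
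Euler genus $O(g\ell)$.
\end{proof}

\section{Eliminating bad pairs}\label{sec:cut}

Every tree has a \emph{centroid}, a vertex whose deletion leaves components with at
most half of the vertices each. To \emph{cut} a large part $A$, we delete from the
forest all edges at a centroid of its tree. This increases the number of parts by at
most $\Delta$, and each resulting part has at most $|A|/2$ vertices.

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
We repeat the following round until there is no bad pair. Find all bad pairs by
planarity testing. Choose a maximal family of bad pairs, no two of which share a
part, and cut every part that occurs in this family.

\medskip
\textbf{There are at most $2\ell$ rounds.}
Suppose that a round turns $F$ into $F'$, and let $A',B'$ be a bad pair of $F'$. Let
$A\supseteq A'$ and $B\supseteq B'$ be parts of $F$. They are large, and they are
adjacent or equal. Moreover,
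\[
F'+(A'\cup B')\ \subseteq\ F+(A\cup B),
\]
so $A,B$ is a bad pair of $F$. By maximality of the family, $A$ or $B$ was cut, and
hence $|A'||B'|\le|A||B|/2$. Thus the largest value of $|A||B|$ over all bad pairs is
at least halved in every round. It starts at no more than $n^2$, and it is at least
$4$ as long as a bad pair exists.

\medskip
\textbf{Each round cuts at most $592g$ parts.}
Let the family consist of $m$ pairs. We show that $m\le296g$, and may assume that
$m\ge6g$. The unions $A\cup B$ of the pairs are disjoint connected sets. Contracting
them and deleting all other vertices gives a simple minor with $m$ vertices. By
Fact~\ref{fact:euler}, its average degree is at most $6+6g/m\le7$. By Tur\'an's
theorem it has an independent set of size at least $m/8$.

Let $U_1,\dots,U_r$, with $r\ge m/8$, be the corresponding unions, and let $F_0$ be
obtained from $F$ by deleting their vertices. The $U_i$ are pairwise non-adjacent, so
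they are the components of $G-V(F_0)$. The graph $F+U_i$ differs from $F_0+U_i$ only
by components that are trees, so $F_0+U_i$ is non-planar. Lemma~\ref{lem:count} gives
$r\le37g$, and so $m\le296g$.

\medskip
In total, the number of parts increases by at most $2\ell\cdot592g\cdot\Delta$.
\end{proof}

\section{Embedding graphs with no bad pairs}\label{sec:embed}

We first show that the cyclic orders which a part presents to its different neighbors
can be chosen separately.

\begin{lemma}[Choosing rotations independently]\label{lem:hubs}
Let $J$ be a connected loopless planar multigraph, and let $X$ be an independent set
such that $J-X$ is non-empty and connected. Given a planar drawing $\psi_x$ of $J$
for each $x\in X$, one can compute in polynomial time a planar drawing of $J$ in
which every $x\in X$ has the same rotation as in $\psi_x$.
\end{lemma}

\begin{proof}
Deleting any subset of $X$ leaves $J$ connected. In particular, no vertex of $X$ is a
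cut vertex. We may therefore draw the blocks of $J$ separately and join the drawings
at the cut vertices. The hypotheses pass to each block, since a path with both ends
in a block stays in that block. A block with two vertices contains at most one vertex
of $X$, and needs no work. So we assume that $J$ is $2$-connected, with at least
three vertices.

Taking the vertices of $X$ one at a time, it suffices to prove the following. Given
$x\in X$ and planar drawings $\phi$ and $\psi$, we can change $\psi$ so that it keeps
its rotation at $x$ and acquires the rotation of $\phi$ at every
$y\in X\setminus\{x\}$. Such a vertex $y$ is not adjacent to $x$, is not a cut vertex
of $J-x$, and has two distinct neighbors. So all its edges lie in a single block $L$
of $J-x$, and $L$ is $2$-connected. We show how to redraw $L$ as in $\phi$, up to
reflection, without changing $\psi$ elsewhere. Doing this for each such block proves
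the lemma.

A component of $(J-x)-V(L)$ has only one neighbor in $L$, so it is adjacent to $x$ by
$2$-connectivity. Hence $J-V(L)$ is connected. In any planar drawing of $J$,
everything outside $L$ therefore lies in one face of $L$. Let $C_\phi$ and $C_\psi$
be the cycles that bound this face in $\phi$ and in $\psi$. Both contain the set $W$
of vertices of $L$ that have a neighbor outside $L$.

The two cycles visit $W$ in the same cyclic order. This is clear if $|W|\le3$.
Otherwise, take the drawing of $L$ given by $\phi$, put a new vertex in the face just
considered, and join it to $W$. The rotation at this vertex is the order of $W$ on
$C_\phi$. It is also the order of $W$ on $C_\psi$, because the vertex is the center
of a subdivided wheel with rim $C_\psi$.

In each of $\phi$ and $\psi$, the complement of this face is a closed disk that
contains $L$ and nothing else of $J$. By the last paragraph, some homeomorphism from
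the first disk to the second takes each vertex of $W$ to itself. We use it to replace
the drawing of $L$ in $\psi$ by the one in $\phi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:embed}]
Let $F$ be the forest. For a part $A$, form the multigraph $J_A$ from $F+A$ as
follows. Contract the tree of each part $B$ adjacent to $A$ to a vertex $x_B$, called
a \emph{hub}, and delete the trees of the parts that are neither equal nor adjacent
to $A$. The hubs are independent, deleting them leaves the connected graph $G[A]$,
and the edges at $x_B$ are those of $E(A,B)$.

If $A$ is large, then $J_A$ is planar, because $A,A$ is not a bad pair. If $A$ is a
single vertex, then $J_A$ is a star with parallel edges. It is then planar, and its
hubs can be given arbitrary rotations.

\medskip
\textbf{Step 1: Choosing an order for each adjacent pair.}
For adjacent parts $A,B$ we find a cyclic order $\sigma_{AB}=\sigma_{BA}$ of $E(A,B)$
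that is the rotation at $x_B$ in some planar drawing of $J_A$, and the rotation at
$x_A$ in some planar drawing of $J_B$. If one of the parts, say $B$, is a single
vertex, we read $\sigma_{AB}$ from any planar drawing of $J_A$.

If both parts are large, we compute a planar drawing of $F+(A\cup B)$. By deletions
and contractions it induces planar drawings of $J_A$ and $J_B$. The rotation at $x_B$
in the first is the order of $E(A,B)$ around the tree of $B$. The rotation at $x_A$
in the second is the order of $E(A,B)$ around the tree of $A$. These two orders
agree, since contracting both trees and keeping only $E(A,B)$ leaves two vertices of
the sphere joined by parallel edges. We take this order as $\sigma_{AB}$.

\medskip
\textbf{Step 2: Drawing the parts.}
By Lemma~\ref{lem:hubs}, we can draw each $J_A$ on its own sphere so that every hub
$x_B$ has rotation $\sigma_{AB}$.

\medskip
\textbf{Step 3: Joining the spheres.}
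Remove a small open disk around every hub. For adjacent parts $A,B$, the edges of
$E(A,B)$ now end on one circle in the sphere of $A$ and on one circle in the sphere
of $B$, in the order $\sigma_{AB}$ on both. Identify these circles by a homeomorphism
that matches the two halves of each edge.

Let $q$ be the number of pairs of distinct adjacent parts. We have drawn $G$ into a
disjoint union of $s\le k$ closed surfaces, of total Euler characteristic $2k-2q$.
Their connected sum has Euler genus $2s-(2k-2q)\le2q$. Contracting every part gives a
simple minor of $G$ with $k$ vertices and $q$ edges, so $q\le3k+3g$ by
Fact~\ref{fact:euler}. The Euler genus of the drawing is thus at most $6k+6g$.
\end{proof}

\end{document}
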